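\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Zl}{\mathbb{Z}_\ell}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}

\title{\Large Geometric Satake equivalence for Frobenius modules\\ and unipotent Langlands parameters}
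\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the cohomological correspondences between moduli stacks of lattice chains with a Frobenius-semilinear endomorphism that need not be invertible. They are exactly the morphisms between tautological vector bundles on the stack $\{XY-qYX=ij\}/\GL_n$, where $Y$ is invertible. This holds over every non-archimedean local field, with $\Zl$-coefficients for every $\ell\neq p$. The Coulomb branch of $F$-crystals is thereby identified with a Ruijsenaars--Schneider space, and a double affine Hecke algebra arises in ordinary homology. Restricting to isocrystals gives the stack of unipotent Langlands parameters.
\end{abstract}

\section{Introduction}

The geometric Satake equivalence describes correspondences between spaces of lattice chains by the invariant theory of the dual group. In mixed characteristic it is due to Zhu \cite{Zhu}. Bando \cite{Ba} compared Schubert varieties in equal and mixed characteristic when the ramification is large, and used this to relate the equivalence to the Springer correspondence. He proposed two further directions: to compare other objects in the two characteristics, and to find a link with the coherent Springer theory of \cite{BCHN}.

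Coherent Springer theory for $\GL_n$ takes place on the stack of unipotent Langlands parameters
\[
\cL=\{(X,Y)\in \mathfrak{gl}_n\times\GL_n\mid XY=qYX\}/\GL_n .
\]
To reach it from lattice chains, one adds a Frobenius. Xiao--Zhu \cite{XZ} constructed correspondences of degree zero between moduli of local shtukas from vector bundles on the locus $X=0$. Zhu \cite{ZhuT} proved the tame categorical local Langlands correspondence, building on Bezrukavnikov's description of the affine Hecke category. Hecke categories in the two characteristics are compared in \cite{Ba2,BC}. The results of \cite{XZ,ZhuT} concern isocrystals, whose Frobenius is invertible.

In this paper we drop the invertibility, and find the dual side of the resulting theory for $\GL_n$. Let $F$ be any non-archimedean local field, with residue field $\mathbb{F}_q$ of characteristic $p$ and uniformizer $\varpi$. Let $\mu=(\mu_1,\dots,\mu_r)$ be a word in the letters $0,1,\dots,n$ and $-n$. Let $\cX_\mu$ be the stack of chains $L_0,\dots,L_r$ of rank $n$ lattices of type $\mu$, together with an arbitrary map
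\[
\varphi\colon \sigma^*L_0\to L_r .
\]
Let $\Corr(\mu,\nu)$ be the group of cohomological correspondences, in all degrees and with $\Zl$-coefficients, supported on pairs of such chains in one Frobenius module. These groups form a category. Precise definitions are in \S\ref{scn:prelim}.

On the other side, let $V=\Zl^n$ and $\check G=\GL(V)$, and put
\[
\cY=\{(X,Y,i,j)\in \mathrm{End}(V)\times\GL(V)\times V\times V^*\mid XY-qYX=ij\}.
\]
The representation $V_\mu=\bigotimes_t\bigwedge^{\mu_t}V$, where $\bigwedge^{-n}$ means $\det^{-1}$, defines a vector bundle on $\cY/\check G$. Our main theorem is as follows.

\begin{thm}\label{thm:main}
For every $F$, every $n\geq1$ and every prime $\ell\neq p$, there are isomorphisms
\[
\Corr(\mu,\nu)\cong \Hom_{\cY/\check G}(V_\mu,V_\nu)
\]
compatible with composition. Up to a shift depending on $\mu$ and $\nu$, the cohomological degree corresponds to the grading in which $X$ and $j$ have degree $2$, and $Y$ and $i$ have degree $0$.
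\end{thm}

In particular, the category depends on $F$ only through $q$, with no condition on the ramification.

For the empty word, $\cX_\emptyset$ is the stack of possibly degenerate $F$-crystals. The ring $\Corr(\emptyset,\emptyset)$ is a Coulomb branch in the sense of \cite{BFN}, except that the matter representation is semilinear. It is defined by ordinary homology, yet it is of the multiplicative type usually produced by $K$-theory.

\begin{thm}\label{thm:coulomb}\hfill
\begin{enumerate}
\item[(i)] We have $\Corr(\emptyset,\emptyset)\cong\cO(\cY)^{\check G}$. Over $\overline{\mathbb{Q}}_\ell$, the variety $\mathrm{Proj}\bigoplus_{m\geq0}\Corr(\emptyset,(n)^m)$ is smooth of dimension $2n$. The points where $X$ is nilpotent are the points of $\cL$ together with a cyclic vector.
\item[(ii)] The Iwahori version of $\Corr(\emptyset,\emptyset)$ is generated by the Chern roots $x_1,\dots,x_n$, the rotation of the lattice chain and its inverse, and the Demazure--Lusztig operators with parameter $q$. After inverting the $x_a$, it is the double affine Hecke algebra of $\GL_n$ with trivial shift parameter.
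\end{enumerate}
\end{thm}

As an application, we return to isocrystals. Let $\Sht_\mu\subset\cX_\mu$ be the open substack where $\varphi$ is an isomorphism. Let $\Corr^\circ(\mu,\nu)$ be the group of correspondences between these open substacks, with $\Ql$-coefficients. Put $|\mu|=\sum_t\mu_t$.

\begin{thm}\label{thm:isoc}
Take $\Ql$-coefficients.
\begin{enumerate}
\item[(i)] If $|\mu|=|\nu|$, then Theorem \ref{thm:main} induces $\Corr^\circ(\mu,\nu)\cong\Hom_{\cL}(V_\mu,V_\nu)$.
\item[(ii)] Let $b$ be an isocrystal of rank $n$ with automorphism group $J_b$. There is a quasi-coherent sheaf $\cF_b$ on $\cL$, with an action of $J_b$, such that
\[
H_*(X_\mu(b))\cong\Gamma(\cL,V_\mu\otimes\cF_b)
\]
for all affine Deligne--Lusztig varieties $X_\mu(b)$. The $\GL_n(\cO_F)$-invariants of $\cF_1$ form the structure sheaf of $\cL$.
\item[(iii)] The Lie algebra with basis $w_{a,m}$ $(a\geq 0,\ m\in\ZZ)$ and bracket
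\[
[w_{a,m},w_{c,l}]=(q^{-mc}-q^{-la})\,w_{a+c,m+l}
\]
acts on $H_*(X_\mu(b))$ by correspondences commuting with $J_b$. In particular, for $q=p$ it acts on the homology of the reduced Rapoport--Zink space of every $p$-divisible group.
\end{enumerate}
\end{thm}

Here the monodromy operator $X$ is a Chern class and $Y$ is a Frobenius correspondence (Remark \ref{rmk:XY}). One should also be able to deduce Theorem \ref{thm:isoc} from \cite{ZhuT} by Koszul duality, so for that theorem we claim only a direct proof.

The main idea is that $\cX_\mu$, unlike $\Sht_\mu$, contains the locus $\varphi=0$, where equivariant localization is available. This locus corresponds to the part of $\cY$ where $i$ is a cyclic vector for $X$. Both sides of Theorem \ref{thm:main} are then cut out by the same divisibility conditions. They come from Euler classes on one side and from Cauchy determinants on the other. We use no global affine Grassmannian, no comparison with equal characteristic, and no form of the derived Satake equivalence.

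The localization method is that of Braverman--Finkelberg--Nakajima \cite{BFN}. Actions of Coulomb branches on spaces of lattices were constructed in \cite{HKW,GK}. The closest earlier statement is the mirabolic Satake equivalence of \cite{BFGT}, which treats linear maps between two independent spaces over $\mathbb{C}((t))$. The part of $\cY$ where $X$ is invertible, and its relation to the double affine Hecke algebra, were studied in \cite{Ob}. For $q=1$ the equation of $\cY$ is that of \cite{GG}.

Our results are limited to $\GL_n$ and to graded groups of morphisms. We do not construct a dg enhancement, and we do not compare $\cF_1$ with the coherent Springer sheaf itself.

\section{Notations}

Let $k$ be an algebraic closure of $\mathbb{F}_q$. For a perfect $k$-algebra $R$, put $\cO_R=W(R)\otimes_{W(\mathbb{F}_q)}\cO_F$ if $F$ has characteristic zero, and $\cO_R=R[[\varpi]]$ otherwise. Let $\sigma$ be its $q$-Frobenius. A lattice is a projective $\cO_R$-module $L$ of rank $n$, and $\bar L=L/\varpi L$.

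Let $K=L^+\GL_n$, and let $T\subset K$ be the diagonal torus, embedded by Teichm\"uller lifts. The affine Grassmannian $\Gr$ is an increasing union of perfections of projective varieties \cite{Zhu,BS}. All spaces over $k$ are perfect, and ``smooth'' and ``proper'' are understood up to perfection. Fundamental classes are then defined only up to powers of $p$, which are units in $\Zl$. Formulas for fundamental classes are meant up to such a unit.

Put $S=H_T^*(\mathrm{pt})=\Zl[x_1,\dots,x_n]$ and $A=H_K^*(\mathrm{pt})=S^{\mathfrak S_n}$. We write
\[
P(z)=\prod_a(z-x_a),\qquad \Delta=\prod_{a<b}(x_a-x_b),\qquad \Xi=\prod_{a,b}(x_a-qx_b),
\]
and $S'=S[\Delta^{-1}]$. The elements $\Delta$ and $\Xi$ are coprime in the factorial ring $S$. Hence
\begin{equation}\label{eqn:hartogs}
M=M[\Delta^{-1}]\cap M[\Xi^{-1}]\quad\text{for every flat $S$-module $M$.}
\end{equation}

Let $E=A[z]/(P(z))$. Then $S'\otimes_AE$ has a basis of idempotents $e_1,\dots,e_n$ with $ze_a=x_ae_a$. For $I\subset\{1,\dots,n\}$, let $e_I$ be the wedge product of the $e_a$ $(a\in I)$ in increasing order. Let $\Delta_I$ be the product of the $x_a-x_b$ over $a<b$ in $I$, and let $1_I\in\ZZ^n$ be the indicator vector.

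\section{Preliminaries on lattice chains and correspondences}\label{scn:prelim}

\subsection{Lattice chains}

A chain of type $\mu$ consists of lattices $L_0,\dots,L_r$ in $D=L_0[1/\varpi]$ with the following properties. If $\mu_t\geq0$, then $L_{t-1}\subset L_t\subset\varpi^{-1}L_{t-1}$ and $L_t/L_{t-1}$ is a subbundle of rank $\mu_t$ in $\varpi^{-1}L_{t-1}/L_{t-1}$. If $\mu_t=-n$, then $L_t=\varpi L_{t-1}$.

The chains with $L_0$ standard form an iterated Grassmann bundle $\Gr_\mu$. Its $T$-fixed points are indexed by tuples $\bI=(I_t)$ of subsets with $|I_t|=\mu_t$, one for each letter $\mu_t\geq0$. At such a point $L_r=\varpi^{-\alpha(\bI)}L_0$, where $\alpha(\bI)\in\ZZ^n$ is the weight of the corresponding basis vector of $V_\mu$.

We have $\cX_\mu=[N_\mu/K]$, where $N_\mu\to\Gr_\mu$ has fibre $N=\Hom(\sigma^*L_0,L_r)$. Let $\cZ_{\mu\nu}$ classify a point of $\cX_\mu$ together with a chain $L'_0,\dots,L'_s$ of type $\nu$ in $D$ such that
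\[
\varphi\in N':=\Hom(\sigma^*L'_0,L'_s).
\]
There are projections $\pi\colon\cZ_{\mu\nu}\to\cX_\mu$ and $\pi'\colon\cZ_{\mu\nu}\to\cX_\nu$. The map $\pi$ is representable and proper on the closed substack $\cZ^{\leq c}_{\mu\nu}$ where $\varpi^cL_0\subset L_0'\subset\varpi^{-c}L_0$.

\subsection{Cohomological correspondences}\label{ssc:corr}

For a representable morphism $f\colon Z\to X$, put $H(Z\to X)=H^*(Z,f^!\Zl)$. These groups have the products, proper pushforwards and pullbacks of a bivariant theory \cite{FM}. See \cite[Appendix A]{XZ} for sheaves and correspondences on perfect stacks.

Our stacks are of infinite type, so we truncate them. We retain only the class of $\varphi$ in $N/\varpi^mN$, and replace $K$ by a large congruence quotient. For $m\gg c$, the map $\cZ^{\leq c}_{\mu\nu}\to\cX_\mu$ is pulled back from this truncation. The transition maps between truncations are smooth with acyclic fibres, so the bivariant group does not depend on the truncation. Define
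\[
\Corr(\mu,\nu)=\varinjlim_c H(\cZ^{\leq c}_{\mu\nu}\to\cX_\mu).
\]
The truncations of $\cX_\mu$ are smooth. Thus each term is, up to a shift, the equivariant Borel--Moore homology of a truncation of $\cZ^{\leq c}_{\mu\nu}$.

To compose $\xi\in\Corr(\mu,\nu)$ with $\eta\in\Corr(\nu,\tau)$, pull $\eta$ back along $\pi'$, multiply by $\xi$, and push forward along
\[
\cZ_{\mu\nu}\times_{\cX_\nu}\cZ_{\nu\tau}\to\cZ_{\mu\tau}.
\]
This map is proper on bounded parts. The map from $\cZ_{\mu\nu}^{\leq c}$ to any truncation of $\cX_\nu$ factors through a truncation of $\cZ_{\mu\nu}^{\leq c}$, so all this takes place in finite type. Associativity follows from the bivariant axioms. The same formula lets $\Corr$ act on the homology of the spaces of chains in a fixed Frobenius module $(D,\varphi)$ over $k$.

\subsection{The locus $\varphi=0$}

Imposing $\varphi=0$ gives stacks $\cX^0_\mu$, $\cZ^0_{\mu\nu}$ and a category $\Corr^0$. The condition does not depend on the chain. Hence pullback to $\cX_\mu^0$ is a functor
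\[
\rho\colon\Corr\to\Corr^0.
\]
The ring $\cP=\Corr^0(\emptyset,\emptyset)$ is $H^K_*(\Gr)$.

\begin{lemm}\label{lem:free}
The $A$-modules $\Corr(\mu,\nu)$ and $\Corr^0(\mu,\nu)$ are free and lie in even degrees.
\end{lemm}

\begin{proof}
Suppose that two lattices $L,L'$ have constant relative position. Then $L'$ induces a flag of subbundles in $\varpi^{-1}L/L$, and the stabilizer of $(L,L')$ maps onto the stabilizer of this flag. Stratify the Grassmannian of lattices $L\subset L^+\subset\varpi^{-1}L$ by their position relative to the flag. Each stratum is an iterated affine bundle over a product of Grassmann bundles. On it, the relative position of $(L^+,L')$ is constant.

We stratify $\cZ^0_{\mu\nu}$ as follows. First fix the Schubert cell $\Gr_\lambda$ containing $L'_0$. Next choose $L_1,\dots,L_r$ in turn, stratifying each step relative to $L'_0$. Then choose $L'_1,\dots,L'_s$ in turn, stratifying each step relative to $L_r$. Every stratum is smooth. Its cohomology is even and free over $H^*_K(\Gr_\lambda)=S^{W_\lambda}$, where $W_\lambda$ is the stabilizer of $\lambda$. In particular it is free over $A$.

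On a stratum, each of the pairs $(L_0,L'_0)$ and $(L_r,L'_s)$ can locally be put in a fixed diagonal form. So $(N\cap N')/\varpi^mN$ is an iterated affine bundle over the stratum. The corresponding stratum of $\cZ_{\mu\nu}$ is therefore smooth, with the same cohomology. By parity, all the long exact sequences in Borel--Moore homology break into short exact sequences of free modules.
\end{proof}

Passing from $K$ to $T$ tensors all our groups with $S$. We will use localization in the following integral form. An Iwahori orbit in $\Gr$ is, in Teichm\"uller coordinates, an affine space on which $T$ acts through roots. So the locus where some lattice is not $T$-fixed is stratified by pieces that carry a nowhere vanishing function whose weight is a root. On bounded parts, the equivariant Borel--Moore homology of this locus is thus killed by a power of $\Delta$.

In particular, there is an embedding
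\[
\cP\subset S'[u_1^{\pm1},\dots,u_n^{\pm1}],
\]
where $u^\lambda$ is the class of the fixed point $\varpi^{-\lambda}L_0$. It is an $A$-algebra homomorphism, because right convolution on $H^T_*(\Gr)$ commutes with $S$ and with the translations $\varpi^\lambda$.

Define $u(z)=c_0+\dots+c_{n-1}z^{n-1}$ by $u(x_a)=u_a$. The next lemma is the case $\GL_n$ of a theorem of \cite{BFM,YZ}. We give a proof valid in our setting.

\begin{lemm}\label{lem:P}
We have $\cP=A[c_0,\dots,c_{n-1},(u_1\cdots u_n)^{-1}]$.
\end{lemm}

\begin{proof}
The minuscule Schubert varieties give the elements $(u_1\cdots u_n)^{-1}$ and
\[
M_{d,f}=\sum_{|I|=d}\frac{f(x_I)\,u^{1_I}}{\prod_{a\in I,\,b\notin I}(x_a-x_b)},
\]
where $f$ is a symmetric polynomial in $d$ variables.

These generate $\cP$ over $A$. Indeed, let $\lambda$ be dominant. The graded piece of the Schubert filtration indexed by $\lambda$ is identified, through the coefficient of $u^\lambda$, with
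\[
S^{W_\lambda}\cdot\prod_{a<b}(x_a-x_b)^{\lambda_b-\lambda_a}.
\]
Take a product of $(u_1\cdots u_n)^{\lambda_n}$ and of $\lambda_d-\lambda_{d+1}$ elements $M_{d,f}$ for each $d<n$. Such products span this piece. This is because $S^{W_\lambda}$ is generated over $A$ by the symmetric polynomials in $x_1,\dots,x_d$, for those $d$ with $\lambda_d>\lambda_{d+1}$.

Now $\Delta M_{d,f}$ is an alternating polynomial in $x$ with coefficients in $\Zl[c]$, so $M_{d,f}\in A[c]$. Conversely, $M_{1,x^m}$ is the sum of the residues of $z^mu(z)\,dz/P(z)$. For $0\leq m<n$ these elements are related to $c_{n-1},\dots,c_0$ by a unitriangular matrix over $A$.
\end{proof}

Put $E_\mu=\bigotimes_t\bigwedge_A^{\mu_t}E$. Over $S'$ it has a basis $e_\bI$, formed from the $e_{I_t}$ and from the dual of $e_1\wedge\dots\wedge e_n$ for each letter $-n$. The $T$-fixed pairs of chains are the triples $(\bI,\lambda,\bJ)$. Here the first chain is $\bI$, and the second is the translate of $\bJ$ by $\varpi^{-\lambda}$.

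\begin{lemm}\label{lem:zero}
There are isomorphisms
\[
\Corr^0(\mu,\nu)\cong\cP\otimes_A\Hom_A(E_\mu,E_\nu)
\]
compatible with composition. Up to a unit of $S'$, the class of the fixed point $(\bI,\lambda,\bJ)$ sends $e_\bI$ to $u^\lambda e_\bJ$ and kills the other basis vectors.
\end{lemm}

\begin{proof}
The map $\cX^0_\mu\to\cX^0_\emptyset$ is an iterated Grassmann bundle. By the Leray--Hirsch theorem and Poincar\'e duality,
\[
\Corr^0(\mu,\nu)=\cP\otimes_A\Hom_A\bigl(H^K_*(\Gr_\mu),H^K_*(\Gr_\nu)\bigr),
\]
compatibly with composition. The fixed point $(\bI,\lambda,\bJ)$ sends $[\bI]$ to $u^\lambda[\bJ]$ times the product of the tangent weights at $\bI$. It kills the other fixed point classes.

It remains to identify $H_*^K(\Gr_\mu)$ with $E_\mu$ so that $[\bI]$ is a unit multiple of $e_\bI$ over $S'$. For one letter $d\geq0$, use
\begin{equation}\label{eqn:basis}
[I]\longmapsto\Delta_I\prod_{a\in I,\,b\notin I}(x_a-x_b)\cdot e_I .
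\end{equation}
The class $f\cap[\Gr_{(d)}]$ goes to $\pm\sum_If(x_I)\Delta_Ie_I$. So the basis given by Schur polynomials goes, up to sign, to the basis $z^{m_1}\wedge\dots\wedge z^{m_d}$ of $\bigwedge^dE$. For the letter $-n$, use a generator of $(\det E)^{-1}$.

For a general word, each $\bar L_t$ has Chern polynomial $P$, as one checks at the fixed points. Hence $H^K_*(\Gr_\mu)=\bigotimes_tH^K_*(\Gr_{(\mu_t)})$, compatibly with fixed points, and we take the tensor product of the above maps.
\end{proof}

\section{Frobenius modules and the stack $\cY/\check G$}

\subsection{Plan of proof}

Put $B(\mu,\nu)=\Hom_{\cY/\check G}(V_\mu,V_\nu)$. This is an $A$-module, through the characteristic polynomial of $X$. We will identify both $\Corr(\mu,\nu)$ and $B(\mu,\nu)$ with $\Corr^0(\mu,\nu)$ after inverting $\Xi$. We then compare them after inverting $\Delta$, and conclude by (\ref{eqn:hartogs}).

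For $\lambda,\kappa\in\ZZ^n$, put
\[
\varepsilon(\lambda,\kappa)=\prod_{a,b}(x_a-qx_b)^{\max(0,\lambda_b-\kappa_a)}.
\]

\begin{defi}
Let $\xi\in S'[\Xi^{-1}]\otimes_A\Corr^0(\mu,\nu)$, and write $\xi e_\bI=\sum\xi_{\bI,\lambda,\bJ}\,u^\lambda e_\bJ$. We call $\xi$ admissible if, for all $\bI,\lambda,\bJ$,
\[
\xi_{\bI,\lambda,\bJ}\in\varepsilon\bigl(\lambda,\ \lambda+\alpha(\bJ)-\alpha(\bI)\bigr)\cdot S'.
\]
\end{defi}

\subsection{The side of Frobenius modules}

\begin{prop}\label{prop:constr}
The map $\rho\colon\Corr(\mu,\nu)\to\Corr^0(\mu,\nu)$ becomes an isomorphism after inverting $\Xi$. It identifies $S'\otimes_A\Corr(\mu,\nu)$ with the module of admissible elements.
\end{prop}

\begin{proof}
Work on $\cZ^{\leq c}_{\mu\nu}$, truncated at level $m$. Stratify the complement of $\cZ^0_{\mu\nu}$ by the largest $h<m$ with $\varphi\in\varpi^hN$. On such a stratum, $\varpi^{-h}\varphi$ gives a nowhere vanishing section of the vector bundle $\Hom(\sigma^*\bar L_0,\bar L_r)$. The Euler class of this bundle is $\Xi$, because $\sigma^*$ multiplies Chern roots by $q$. So $\Xi$ kills the Borel--Moore homology of the stratum.

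It follows that pushforward from $\cZ^0_{\mu\nu}$ is an isomorphism after inverting $\Xi$. Its composite with $\rho$ is multiplication by the Euler class $\Xi^m$ of $N/\varpi^mN$. This proves the first assertion. By Lemma \ref{lem:free}, $\rho$ is injective.

Now invert $\Delta$. By localization, $S'\otimes_A\Corr(\mu,\nu)$ has a basis consisting of the fundamental classes of the spaces $(N\cap N')/\varpi^mN$ over the fixed points $(\bI,\lambda,\bJ)$. Put $\alpha=\alpha(\bI)$ and $\beta=\alpha(\bJ)$. In terms of the valuations of the matrix entries of $\varphi$,
\[
N=\{v(\varphi_{ab})\geq-\alpha_a\},\qquad N'=\{v(\varphi_{ab})\geq\lambda_b-\lambda_a-\beta_a\}.
\]
Every Teichm\"uller digit of $\varphi_{ab}$ has weight $x_a-qx_b$. Thus $N\cap N'$ is a coordinate subspace of $N$, with normal Euler class $\varepsilon(\lambda,\lambda+\beta-\alpha)$. The map $\rho$ sends its class to this Euler class times the class of the fixed point. The second assertion now follows from Lemma \ref{lem:zero}.
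\end{proof}

\subsection{The dual side}

\begin{lemm}\label{lem:flat}
The scheme $\cY$ is Cohen--Macaulay. It is flat over $A$, of relative dimension $n^2+n$.
\end{lemm}

\begin{proof}
It is cut out by $n^2$ equations in a smooth $\Zl$-scheme of relative dimension $2n^2+2n$, and $A$ is regular. So it is enough to show that every geometric fibre over $\mathrm{Spec}\,A$ has dimension at most $n^2+n$. By scaling $(X,j)$ towards zero and using semicontinuity, we reduce to the fibre where $X$ is nilpotent.

Fix a nilpotent $X$, and let $\mathfrak z$ be its centralizer algebra. Choose $g$ with $gXg^{-1}=qX$. For $Y'=Yg$ and $j'=jg$, the equation becomes $[X,Y']=ij'$. It has a solution only if $j'$ vanishes on $\mathfrak zi$, and then the solutions form a space of dimension at most $\dim\mathfrak z$.

The group $\mathfrak z^\times$ has finitely many orbits on vectors \cite[\S2]{AH}, and the orbit of $i$ is open in $\mathfrak zi$. Hence the pairs $(i,j')$ with $j'(\mathfrak zi)=0$ form a variety of dimension $n$. The conjugacy class of $X$ has dimension $n^2-\dim\mathfrak z$, and there are finitely many nilpotent classes. This gives the bound.
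\end{proof}

\begin{lemm}\label{lem:slice}
There is an isomorphism $\cY[\Xi^{-1}]/\check G\cong\mathrm{Spec}\,\cP[\Xi^{-1}]$ under which $V_\mu$ corresponds to $E_\mu$. When $X=\mathrm{diag}(x_1,\dots,x_n)$, it is given by
\begin{equation}\label{eqn:cauchy}
i_bj_b=-u_b\frac{P(qx_b)}{P'(x_b)},\qquad Y_{ab}=\frac{i_aj_b}{x_a-qx_b}.
\end{equation}
Moreover, $\det Y=\pm q^{n(n-1)/2}u_1\cdots u_n$.
\end{lemm}

\begin{proof}
Suppose that $i$ is not cyclic for $X$ at some geometric point. Then there is a covector $\eta\neq0$ with $\eta X=c\eta$ and $\eta i=0$. The equation of $\cY$ gives $c\,\eta Y=q\,\eta YX$. So both $c$ and $c/q$ are eigenvalues of $X$, and $\Xi=0$.

Hence, where $\Xi$ is invertible, there is a unique identification of $(V,X,i)$ with $(E,z,1)$. The linear map $Y\mapsto XY-qYX$ has determinant $\Xi$, so $Y$ is determined by $j$. The residue pairing on $E$ is perfect, and $P(qz)\in E$ has norm $\pm\Xi$. So we can write
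\[
j(f)=-\mathrm{Res}\,\frac{f(z)u(z)P(qz)}{P(z)}\,dz
\]
for a unique polynomial $u(z)$ of degree less than $n$. This gives (\ref{eqn:cauchy}).

Cauchy's determinant gives $\det Y=\pm q^{n(n-1)/2}\Delta^2\Xi^{-1}\prod_bi_bj_b$, which is the stated value. So $Y$ is invertible exactly when $u_1\cdots u_n$ is. We conclude by Lemma \ref{lem:P}.
\end{proof}

By Lemmas \ref{lem:zero} and \ref{lem:slice}, we obtain an identification
\begin{equation}\label{eqn:ident}
B(\mu,\nu)[\Xi^{-1}]=\Corr^0(\mu,\nu)[\Xi^{-1}]
\end{equation}
compatible with composition.

\begin{prop}\label{prop:coh}
Under (\ref{eqn:ident}), $S'\otimes_AB(\mu,\nu)$ is the module of admissible elements.
\end{prop}

\begin{proof}
Over $S'$ we may diagonalize $X$, which reduces $\check G$ to its diagonal torus. Let $C$ be the coordinate ring of the locus $X=\mathrm{diag}(x_1,\dots,x_n)$. It is generated over $S'$ by the $i_a$, $j_b$, $Y_{ab}$ and $(\det Y)^{-1}$. An element of $S'\otimes_AB(\mu,\nu)$ is a matrix over $C$ whose entry from $\bI$ to $\bJ$ has weight $\alpha(\bJ)-\alpha(\bI)$.

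By Lemma \ref{lem:flat}, $C$ embeds in $C[\Xi^{-1}]=S'[\Xi^{-1}][u_a^{\pm1},i_a^{\pm1}]$. The monomial $u^\lambda i^\gamma$ has weight $\gamma$, and (\ref{eqn:ident}) is obtained by setting all $i_a=1$. Put
\[
m(\lambda,\kappa)=\varepsilon(\lambda,\kappa)\,u^\lambda i^{\kappa-\lambda},\qquad C'=\bigoplus_{\lambda,\kappa}S'\,m(\lambda,\kappa).
\]
We have to prove that $C=C'$.

The exponents in $\varepsilon$ are subadditive, so $C'$ is a ring. By (\ref{eqn:cauchy}), for any subsets $I,J$ we have, up to a unit of $S'$,
\begin{equation}\label{eqn:minor}
m(1_J,1_I)=\frac{\prod_{a\in I}i_a\prod_{b\in J}j_b}{\prod_{a\in I,\,b\in J}(x_a-qx_b)}.
\end{equation}
This includes $i_a$, $j_b$ and $Y_{ab}$. Also $(\det Y)^{-1}$ is a unit multiple of $m(-\mathbf 1,-\mathbf 1)$, where $\mathbf 1=(1,\dots,1)$. Hence $C\subset C'$.

Conversely, we claim that (\ref{eqn:minor}) lies in $C$. If $|I|\geq|J|$, enlarge $(Y_{ab})_{a\in I,b\in J}$ to a square matrix by adding the columns $(x_a^hi_a)_a$ for $0\leq h<|I|-|J|$. If $|I|<|J|$, add instead the rows $(x_b^hj_b)_b$ for $0\leq h<|J|-|I|$. By the Cauchy--Vandermonde formula, the determinant is the right side of (\ref{eqn:minor}) times $\pm\Delta_I\Delta_J$ and a power of $q$. This proves the claim.

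Finally, let $(\lambda,\kappa)$ be arbitrary. After multiplying by a power of $\det Y$, we may assume that all entries are nonnegative. For $h\geq1$, put $J_h=\{b\mid\lambda_b\geq h\}$ and $I_h=\{a\mid\kappa_a\geq h\}$. The number of $h$ with $b\in J_h$ and $a\notin I_h$ is $\max(0,\lambda_b-\kappa_a)$. Therefore
\[
m(\lambda,\kappa)=\prod_hm(1_{J_h},1_{I_h})\in C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The module $S\otimes_A\Corr(\mu,\nu)$ satisfies (\ref{eqn:hartogs}) by Lemma \ref{lem:free}. The module $S\otimes_AB(\mu,\nu)$ satisfies it too. Indeed, by Lemma \ref{lem:flat} it is the module of $\check G$-invariants in a flat $S$-module, and invariants commute with intersections and flat base change.

Both modules lie in $S'[\Xi^{-1}]\otimes_A\Corr^0(\mu,\nu)$. They agree after inverting $\Xi$, by Proposition \ref{prop:constr} and (\ref{eqn:ident}). They agree after inverting $\Delta$, by Propositions \ref{prop:constr} and \ref{prop:coh}. So they are equal. Since $S$ is faithfully flat over $A$, we get $\Corr(\mu,\nu)=B(\mu,\nu)$ inside $\Corr^0(\mu,\nu)[\Xi^{-1}]$. Both embeddings respect composition.

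In $\Corr^0$, each $x_a$ has degree $2$ and each $u_a$ has degree $0$. The factor in (\ref{eqn:basis}) is homogeneous, of degree depending only on $|I|$. The assertion about degrees thus follows from (\ref{eqn:cauchy}).
\end{proof}

\begin{rmk}\label{rmk:XY}
For $\mu=\nu=(1)$, the endomorphism $X$ is the first Chern class of $L_1/L_0$. By (\ref{eqn:basis}) and (\ref{eqn:cauchy}), $Y$ sends $[b]$ to
\[
\pm u_b\sum_a\prod_{c\neq a}\frac{x_c-qx_b}{x_c-x_a}\,[a].
\]
This is the localization of the class of the smooth locus $L_0'=L_1$. Over $\Sht_{(1)}$, that locus is the graph of $L_\bullet\mapsto\varphi L_\bullet$.
\end{rmk}

\subsection{The Coulomb branch and its Iwahori version}

\begin{proof}[Proof of Theorem \ref{thm:coulomb}]
(i) Multiplying $\varphi$ by $\varpi^{-m'}$ identifies $\Corr(\emptyset,(n)^m)$ with $\Corr((n)^{m'},(n)^{m+m'})$. This defines the graded ring in the statement. By Theorem \ref{thm:main}, it is the ring of semi-invariants on $\cY$ for the characters $\det^m$. By the Hilbert--Mumford criterion, its $\mathrm{Proj}$ is the quotient of the locus where $i$ generates $V$ under $X$ and $Y$. The group $\check G$ acts freely there.

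Let $Z$ be orthogonal, for the trace form, to the image of the differential of $XY-qYX-ij$. Then $YZ=qZY$, $ZX=qXZ$ and $Zi=0$. So $\ker Z$ contains $i$ and is stable under $X$ and $Y$, which forces $Z=0$. Hence the quotient is smooth of dimension $2n$.

If $j=0$, then $X$ is conjugate to $qX$, so it is nilpotent. Conversely, let $X$ be nilpotent. If $j$ vanishes on $\ker X$, then $\ker X$ is stable under $Y$. Otherwise $i\in\mathrm{im}\,X$, and $\mathrm{im}\,X$ is stable under $Y$. By induction on $n$, the case $X=0$ being clear, $X$ and $Y$ preserve a common complete flag. Then $ij=XY-qYX$ is strictly triangular. So $jwi=\mathrm{tr}(w\,ij)=0$ for every monomial $w$ in $X$ and $Y$. As $i$ is cyclic, $j=0$.

(ii) In the Iwahori version, $L_0$ is replaced by a complete periodic lattice chain, each member of which is stable under $\varphi$. Stratify the space of pairs of chains by their relative position $w\in\widetilde W=\ZZ^n\rtimes\mathfrak S_n$. The strata are iterated affine bundles over Iwahori orbits. So the convolution algebra is $S$-free, with one generator for each $w$.

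As in Proposition \ref{prop:constr}, restriction to $\varphi=0$ and localization embed it in $\mathrm{Frac}(S)\rtimes\widetilde W$. Here $\ZZ^n$ acts trivially on $S$. The tangent directions of the orbit of $w$ are indexed by the inversions of $w$, and so are the conditions imposed on $\varphi$. Hence the generator for $w$ has leading term
\begin{equation}\label{eqn:leading}
\prod\frac{x_a-qx_b}{x_a-x_b}\cdot w,
\end{equation}
where the product is over the inversions and $x_a-x_b$ is the finite part of the affine root.

For a simple reflection $s_a$, the closure of the stratum is computed in rank two. Let $\bar\varphi$ have matrix $\left(\begin{smallmatrix}f&g\\0&h\end{smallmatrix}\right)$, and let the second line be spanned by $(1,t)$. The closure is $ht^{q-1}=f+gt^q$. It is smooth over the projective line, and its fibre at $t=0$ is $f=0$. So its class is
\[
T_a=\frac{x_a-qx_{a+1}}{x_a-x_{a+1}}\,s_a+\frac{(q-1)x_a}{x_a-x_{a+1}},
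\]
which is the Demazure--Lusztig operator. An element of length zero is its own class. The product of these classes along a reduced expression of $w$ has leading term (\ref{eqn:leading}). Such products therefore form an $S$-basis. After inverting the $x_a$, this is the realization of the double affine Hecke algebra by difference-reflection operators \cite{Ob}.
\end{proof}

\section{Isocrystals and unipotent Langlands parameters}

In this section the coefficients are $\Ql$. We omit shifts and Tate twists when they play no role.

\subsection{Preliminaries on determinantal varieties}

Let $M$ be the space of $n\times n$ matrices, with its $\GL_n\times\GL_n$-action. Let $\iota\colon\GL_n\to M$ be the inclusion. For $0\leq d\leq n$, let $M_d$ be the smooth variety of pairs $(g,W)$, where $W$ is a subspace of codimension $d$ containing the image of $g$. Let $f_d\colon M_d\to M$ be the projection.

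The matrices of corank $m$ have codimension $m^2$. The fibre of $f_d$ over them is a Grassmannian of dimension $d(m-d)$. So $f_d$ is a small resolution of the locus of corank at least $d$, and
\[
\IC_d=f_{d*}\Ql[n^2-d^2]
\]
is a simple perverse sheaf. The following lemma is standard; we include its proof.

\begin{lemm}\label{lem:det}
The graded pieces of the weight filtration of $\iota_!\Ql[n^2]$ are, from the top, $\IC_0,\IC_1,\dots,\IC_n$. The connecting map $\IC_d\to\IC_{d+1}[1]$ is a nonzero multiple of the class of the incidence variety $\{W'\subset W\}\subset M_d\times_MM_{d+1}$.
\end{lemm}

\begin{proof}
The sheaf is perverse because $\iota$ is affine. For every prime power $Q$, the sum
\[
\sum_d(-1)^dQ^{d(d-1)/2}\binom md_Q
\]
is $1$ if $m=0$ and $0$ otherwise. Comparing Frobenius traces shows that the composition factors are the $\IC_d(-d(d-1)/2)$. They have weights $n^2-d$. The first assertion follows from \cite[5.3.5]{BBD}.

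The part of $M_d\times_MM_{d+1}$ over corank $d+1+h$ has dimension $n^2-d^2-d-1-h-h^2$. So $\Hom(\IC_d,\IC_{d+1}[1])$ is the top Borel--Moore homology of this fibre product. It is spanned by the class of the incidence variety, which is the closure of the part $h=0$.

Finally, take stalks at a matrix of corank $d+1$. The spectral sequence of the filtration converges to zero. It degenerates at the second page, because the stalks of the graded pieces are pure. The last nonzero stalk is that of $\IC_{d+1}$. So the connecting map into it is nonzero.
\end{proof}

\subsection{Restriction to local shtukas}

The map $\varphi\colon\sigma^*L_0\to L_r$ is an isomorphism exactly when the determinant of $\varphi$ on $D$ has valuation $-|\mu|$. So if $|\mu|=|\nu|$, then $\pi^{-1}\Sht_\mu=\pi'^{-1}\Sht_\nu$. We define $\Corr^\circ(\mu,\nu)$ as in \S\ref{ssc:corr}, using these open substacks. Restriction $\Corr(\mu,\nu)\to\Corr^\circ(\mu,\nu)$ respects composition.

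Put $\mu[d]=(\mu,\,n-d,\,-n)$. A point of $\cX_{\mu[d]}$ is a point of $\cX_\mu$ together with a subspace $W\subset\bar L_r$ of codimension $d$ containing the image of $\bar\varphi$. Thus $\cX_{\mu[d]}\to\cX_\mu$ is the base change of $f_d$ along the smooth map
\[
\bar\varphi\colon\cX_\mu\to[M/\GL_n\times\GL_n].
\]
The incidence variety defines an element $\partial_d\in\Corr(\mu[d],\mu[d+1])$.

\begin{lemm}\label{lem:koszul}
Under Theorem \ref{thm:main}, $\partial_d$ is a nonzero multiple of the contraction $\bigwedge^{n-d}V\to\bigwedge^{n-d-1}V$ with the covector $jY^{-1}$, tensored with the identity of $V_\mu\otimes\det^{-1}$.
\end{lemm}

\begin{proof}
Consider the bundle of hyperplanes $W'\subset W$ over $\cX_{\mu[d]}$. The incidence variety is the transverse zero locus of the map $\sigma^*\bar L_0\to W/W'$ on it. So $\rho(\partial_d)$ sends $[I]$ to
\[
\sum_{a\in I}\frac{\prod_b(x_a-qx_b)}{\prod_{b\in I\setminus a}(x_a-x_b)}\,[I\setminus a].
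\]
By (\ref{eqn:basis}), $[I]=\pm\Delta_I^{-1}\prod_{a\in I}P'(x_a)\,e_I$, with a sign depending only on $|I|$. In the basis $e_I$, our map is therefore, up to sign, contraction with the covector
\[
j'_a=\frac{\prod_b(x_a-qx_b)}{P'(x_a)}.
\]
By (\ref{eqn:cauchy}) with $i_a=1$ and Lagrange interpolation,
\[
(j'Y)_b=j_b\sum_a\frac{\prod_{c\neq b}(x_a-qx_c)}{P'(x_a)}=j_b.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isoc}(i)]
Let $\mathcal G=\pi_*\pi^!\Ql$, formed from $\cZ^{\leq c}_{\mu\nu}$. Pull back the filtration of Lemma \ref{lem:det} to $\cX_\mu$, apply $\Hom^*(-,\mathcal G)$, and pass to the limit over $c$. The sheaf $\iota_!\Ql$ gives $\Corr^\circ(\mu,\nu)$. The sheaf $\IC_d$ gives $\Corr(\mu[d],\nu)$, by base change and the equality
\[
\cZ_{\mu[d],\nu}=\cX_{\mu[d]}\times_{\cX_\mu}\cZ_{\mu\nu}.
\]
We obtain a spectral sequence converging to $\Corr^\circ(\mu,\nu)$, whose edge map is restriction. Its first page is
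\[
\Corr(\mu[n],\nu)\to\dots\to\Corr(\mu[1],\nu)\to\Corr(\mu,\nu),
\]
with differentials given, up to nonzero scalars, by composition with the $\partial_d$.

By Theorem \ref{thm:main} and Lemma \ref{lem:koszul}, this is obtained from the Koszul complex of $jY^{-1}$ on $\cY$ by tensoring with $\Hom(V_\mu,V_\nu)$ and taking $\check G$-invariants. On the locus $j=0$ the matrix $X$ is nilpotent. By Lemma \ref{lem:flat}, this locus has codimension $n$ in the Cohen--Macaulay scheme $\cY$. So the Koszul complex is a resolution of its coordinate ring.

Taking invariants is exact over $\Ql$. Hence restriction identifies $\Corr^\circ(\mu,\nu)$ with
\[
\bigl(\Hom(V_\mu,V_\nu)\otimes\cO(\{XY=qYX\})[i_1,\dots,i_n]\bigr)^{\check G}.
\]
Since $|\mu|=|\nu|$, the centre of $\check G$ acts trivially on $\Hom(V_\mu,V_\nu)$. So the invariants do not involve $i$, and they are $\Hom_\cL(V_\mu,V_\nu)$.
\end{proof}

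\subsection{Affine Deligne--Lusztig varieties}

Let $b\in\GL_n(\cO_k[1/\varpi])$ and $\varphi=b\sigma$. The affine Deligne--Lusztig variety $X_\mu(b)$ classifies chains of type $\mu$ in this isocrystal with $\varphi L_0=L_r$. It is empty unless $|\mu|=e$, where $e=-v(\det b)$. It is an increasing union of proper subschemes, and $H_*(X_\mu(b))$ is the limit of their homology groups.

\begin{proof}[Proof of Theorem \ref{thm:isoc}(ii), (iii)]
By \S\ref{ssc:corr} and part (i), $V_\mu\mapsto H_*(X_\mu(b))$ is a linear functor $\mathsf H$ on the vector bundles $V_\mu$ over $\cL$ with $|\mu|=e$. It commutes with $J_b$. Every irreducible representation of $\check G$ of central weight $e$ is a summand of such a $V_\mu$. So $\mathsf H$ extends to the bundles attached to all representations $U$ of central weight $e$. We set it equal to zero in the other central weights.

Put $\cF_b=\bigoplus_UU^*\otimes\mathsf H(U)$, where $U$ runs over the irreducible representations. Then $\mathsf H(U)=(U\otimes\cF_b)^{\check G}$ for all $U$.

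Let $\Omega$ be a finite-dimensional subrepresentation of $\cO(\{XY=qYX\})$. It gives a morphism of vector bundles $U\to U\otimes\Omega^*$, natural in $U$. Applying $\mathsf H$ gives an equivariant map $\Omega\otimes\cF_b\to\cF_b$. Since $\mathsf H$ is a functor, these maps make $\cF_b$ an equivariant module, that is, a quasi-coherent sheaf on $\cL$ with the required sections.

By Lang's theorem, $\Sht_\emptyset$ is the classifying stack of $\GL_n(\cO_F)$. The fibre of $\cZ_{\emptyset\mu}$ over its point is $X_\mu(1)$ when $|\mu|=0$. Therefore
\[
H_*(X_\mu(1))^{\GL_n(\cO_F)}=\Corr^\circ(\emptyset,\mu)=\Gamma(\cL,V_\mu),
\]
naturally in $\mu$. This proves (ii).

For (iii), let $w_{a,m}$ be the endomorphism of $V_\mu$ obtained from $X^aY^m\in\mathfrak{gl}_n$ through the Lie algebra action. The relation $YX=q^{-1}XY$ gives the stated bracket, and we apply $\mathsf H$. If $F=\mathbb{Q}_p$ and $\mu$ is a single nonnegative letter, the $X_\mu(b)$ are the perfections of the reduced Rapoport--Zink spaces for $\GL_n$ \cite[\S3]{Zhu}.
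\end{proof}

\end{document}
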